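\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rst}{Rst}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\begin{document}
\title{Mumford Forms of Spectral Curves and Genus One Gromov-Witten Invariants of Local Calabi-Yau Manifolds}
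\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a semi-projective Calabi-Yau manifold with a GKM torus action, we restrict the equivariant quantum cohomology to a line of equivariant parameters and obtain an algebraic curve. We show that in every dimension the genus one potential is $-\frac1{24}$ times the logarithm of the Mumford form of this curve, up to explicit local terms. From this we deduce a closed genus one mirror formula for every smooth semi-projective toric Calabi-Yau manifold of dimension at least three, with any number of K\"ahler parameters and arbitrary torus weights. Its holomorphic ambiguity is a product of principal $A$-determinants of the faces of codimension at most two, and the exponents involve Dedekind sums. In the appendix we recover Hu's formula for split bundles over projective spaces.
\end{abstract}

\section{Introduction}

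A Calabi-Yau manifold of dimension at least four has non-equivariant Gromov-Witten invariants only in genus zero and genus one. The genus zero invariants are given by mirror theorems in great generality. In genus one, the prediction of \cite{BCOV} is that the potential has two parts. One consists of logarithms of determinants of periods. The other, the \emph{holomorphic ambiguity}, consists of logarithms of discriminants. Zinger \cite{Zi} and Popa \cite{Po} proved formulae of this shape for complete intersections in projective spaces; see \cite{KL} for another approach and \cite{EFM} for the B-model.

Hu \cite{Hu} carried Zinger's method over to the local spaces $\mathrm{Tot}\big(\bigoplus_k\cO(-a_k)\to\PP^{r-1}\big)$, and proved in particular the formula of Klemm and Pandharipande \cite{KP} for $K_{\PP^3}$. These spaces have one K\"ahler parameter. For toric Calabi-Yau threefolds, the remodeling theorem \cite{BKMP,EO,FLZ} allows any number of parameters and expresses the genus one potential through the mirror curve. For a general local Calabi-Yau manifold of higher dimension there are two obstacles.
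\begin{enumerate}
\item As Hu points out, the summations in \cite{Zi,Po,Hu} depend on the permutation symmetry of projective space. Givental's elliptic formula \cite{Gi} needs no symmetry, but it gives the potential only after two integrations. (See \cite{TY} for a recent evaluation on instanton moduli spaces.)
\item When the affinization has non-isolated singularities, the discriminant has several components, and the invariants depend on the torus weights. We know of no general prediction for the exponents of these components.
\end{enumerate}

Our method is to let the equivariant parameter vary and to apply the residue theorem to it. Let $X$ be a Calabi-Yau GKM manifold of dimension $n$ with torus $\T$ (definition \ref{def}). Examples are the toric Calabi-Yau manifolds, and the Calabi-Yau total spaces of sums of negative line bundles over projective GKM manifolds, such as $K_{G/P}$. For $t\in H^2_\T(X)$ put $Q^\beta=e^{t\cdot\beta}$ and
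\begin{equation}\label{F1}
F_1(\lambda)=-\frac1{24}\int_Xt\,c_{n-1}(X)+\sum_{\beta\ne0}N_{1,\beta}(\lambda)Q^\beta .
\end{equation}
Here the equivariant genus one invariants $N_{1,\beta}$ are rational functions of $\lambda\in\mathrm{Lie}\,\T$, homogeneous of degree zero.

Choose a second point $\mu\in\mathrm{Lie}\,\T$. The spectrum of the quantum cohomology over the line $s\lambda+\mu$ is a smooth curve $s:C\to\PP^1$. Each compact invariant curve of $X$ gives two ramification points $b\in C$. Each non-compact invariant curve gives a point $y\in C$, and we denote its weight by $w_y$. Each fixed point $\alpha$ gives a point over $s=\infty$. Let $\Delta$ be the quantum Euler class and $u$ the canonical coordinate, and put $\varpi=ds/\Delta$. Evaluating Mumford's isomorphism on $\varpi$ and on the classical basis of $H^*_\T(X)$ gives a function $\fm(\varpi)$ of $Q$, see (\ref{mdef}). Our first main theorem is the following.

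\begin{theorem}\label{A}
Let $X$ be a Calabi-Yau GKM manifold of dimension $n$, and let $\lambda,\mu$ be very general. Up to a term independent of $t$,
\begin{equation}\label{mainA}
48F_1(\lambda)=-2\log\fm(\varpi)+\sum_b\log\kappa_b+(n-3)\sum_\alpha\log\Delta_\alpha(\lambda)
+\sum_y\Big(\log\Res_y\varpi-\frac{2\,\partial_su(y)}{w_y(\lambda)}\Big),
\end{equation}
where $\kappa_b$ is the local coefficient (\ref{kappa}).
\end{theorem}

The arguments of the logarithms are algebraic in the structure constants of the small quantum product and their first derivatives. So (\ref{mainA}) carries out both integrations in Givental's formula.

For toric manifolds every term can be computed. Let $\mathsf N$ be a lattice of rank $n\ge3$ with a primitive linear form $h$. Let $P\subset\{h=1\}$ be a lattice polytope of dimension $n-1$, with lattice points $v_1,\dots,v_m$. A regular unimodular triangulation of $P$ defines a toric Calabi-Yau manifold $X$, with $\mathrm{Lie}\,\T=\mathsf N_\C$. Its equivariant divisor classes satisfy $\sum_i\chi(v_i)D_i=\chi$ for all characters $\chi$. In the next formulae $\beta$ runs over the integer relations $\sum\beta_iv_i=0$. Put
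\begin{equation}
I(a)=\sum_\beta\prod_{i=1}^ma_i^{D_i+\beta_i}\frac{\Gamma(1+D_i)}{\Gamma(1+D_i+\beta_i)},\qquad
g_i(a)=\sum_{\substack{\beta_i<0\\ \beta_j\ge0\ (j\ne i)}}\frac{(-1)^{\beta_i}(-\beta_i-1)!}{\prod_{j\ne i}\beta_j!}\,a^\beta .
\end{equation}
The mirror map is $t=\sum_i(\log a_i-g_i)D_i$. We need three further objects.
\begin{itemize}
\item For a lattice point $c=\sum k_iv_i$ ($k_i\in\mathbb Z^{\ge0}$) of the cone over $P$, the series $\partial^cI=\prod\partial_{a_i}^{k_i}I$ depends only on $c$. The components of the $\partial^cI$, $h(c)\le p$, in a $\C$-basis of $H_\T^{\le2p}(X)$ form a square matrix. Let $W_p$ be its determinant, and let
\[
J_p=\prod_{k=0}^pW_{p-k}^{(-1)^k\binom{n+1}k}.
\]
\item For a face $\Gamma$ of $P$, let $E_\Gamma$ be the principal $A$-determinant \cite[chapter 10]{GKZ} of $\sum_{v_i\in\Gamma}a_ix^{v_i}$. It is the resultant of the logarithmic derivatives of this polynomial.
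\item For a facet $F$, let $\ell_F$ be the primitive integral form that vanishes on $F$ and is non-negative on $P$. For a face $G=F\cap F'$ of codimension two, let $\ell_0=\ell_F,\ell_1,\dots,\ell_{k+1}=\ell_{F'}$ be the primitive generators of a unimodular subdivision of the cone spanned by $\ell_F$ and $\ell_{F'}$. Put
\[
\sigma_G=\sum_{i=0}^k\Big(3-\frac{\ell_i}{\ell_{i+1}}-\frac{\ell_{i+1}}{\ell_i}\Big).
\]
This does not depend on the subdivision. It is twelve times the local Todd class of the cone, and it involves a Dedekind sum, as in \cite{Pom}.
\end{itemize}
Each $J_p$ and each $E_\Gamma$ is a constant times a monomial times a power series with constant term $1$ in the $a^\beta$, where $\beta$ lies in the Mori cone. We denote these power series by $\bar J_p$ and $\bar E_\Gamma$. Our second main theorem is the following.

\begin{theorem}\label{B}
For every toric Calabi-Yau manifold $X$ as above,
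\begin{multline}\label{mainB}
\sum_{\beta\ne0}N_{1,\beta}(\lambda)Q^\beta=-\frac1{24}\sum_{i=1}^mg_i\int_XD_i\,c_{n-1}(X)+\frac12\sum_{p=2}^{n-1}(p-1)\log\bar J_p+\frac{(n-2)(9n-7)}{48}\log\bar E_P\\
+\frac1{24}\sum_F\Big(3(n-2)-\frac{h(\lambda)}{\ell_F(\lambda)}\Big)\log\bar E_F-\frac1{24}\sum_G\sigma_G(\lambda)\log\bar E_G ,
\end{multline}
where $F$ and $G$ run over the faces of $P$ of codimension one and two.
\end{theorem}

For example, the resolved conifold has $g_i=0$, $\bar E_F=\bar E_G=1$ and $\bar E_P=\bar J_2^{-1}=1-Q$. The right side is $-\frac1{12}\log(1-Q)$, so $N_{1,d}=\frac1{12d}$.

The idea that $e^{F_1}$ is the partition function of a chiral boson on a curve comes from dimension three \cite{DV,BKMP}, and from Frobenius manifolds on Hurwitz spaces \cite{KK}. In those cases the curve is the mirror itself. Here it is an auxiliary curve depending on $\mu$, and its periods play no role in (\ref{mainA}). We treat only local spaces, and do not address the conjectures of \cite{Hu} on compact complete intersections.

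In section 2 we construct the curve $C$ and prove that it is smooth. In section 3 we compute the variation of the Mumford form of a branched cover. Theorem \ref{A} is proved in section 4, and theorem \ref{B} in section 5. The appendix compares (\ref{mainB}) with two known cases.

\medskip
\noindent\textbf{Notations}:
\begin{enumerate}
\item $[z^k]f$ is the coefficient of $z^k$ in $f$.
\item $\Tr$ is the sum over the sheets of a cover, and $\tr$ is the trace of a matrix.
\item $\Res$ denotes a residue and $\Rst$ a resultant.
\item Derivations $\delta$ in the K\"ahler parameters are always taken with $s$ fixed. Formula (\ref{mainA}) means that both sides have the same derivative for every such $\delta$.
\end{enumerate}

\section{The spectral curve and genus zero generating functions}

\subsection{Equivariant quantum cohomology}

\begin{definition}\label{def}
A \emph{Calabi-Yau GKM manifold} is a smooth connected variety $X$ of dimension $n\ge2$, with an action of a torus $\T$, such that:
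\begin{itemize}
\item $X$ is equivariantly projective over an affine variety which is contracted to a point by a one-parameter subgroup of $\T$;
\item the fixed points are isolated, and the tangent weights at each of them are pairwise linearly independent;
\item $c_1(X)\cdot\beta=0$ for all curve classes $\beta$.
\end{itemize}
\end{definition}

Each weight at a fixed point is tangent to an invariant curve. We call this curve an \emph{edge} if it is $\PP^1$, and a \emph{leg} if it is $\C$. The module $H^*_\T(X)$ is free. We fix a basis $\phi_0=1,\phi_1,\dots$ with $\phi_j\in H_\T^{2d_j}(X)$, so $d_j\ge1$ for $j\ne0$.

Let $\Lambda$ be the ring of power series in the $Q^\beta$, where $\beta$ is a lattice point of the cone spanned by the edges. Let $K$ be the algebraic closure of its fraction field. A class $D\in H^2_\T(X)$ defines the derivation $\delta$ in the direction $D$ of the variable $t$, with $\delta Q^\beta=(D\cdot\beta)Q^\beta$. The elements of $K$ killed by all $\delta$ are the complex numbers.

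The evaluation maps are proper. Hence the big quantum product is polynomial in the equivariant parameters. At $t\in H^2_\T(X)$, its structure constants and their first derivatives in all directions are homogeneous polynomials with coefficients in $\Lambda$, because $c_1(X)\cdot\beta=0$.

After localization the product is semisimple, with idempotents $\partial/\partial u_\alpha$ indexed by the fixed points. We normalize the canonical coordinates by $u_\alpha=t|_\alpha+O(Q)$. The eigenvalues of $D*$ are $p_\alpha=\delta u_\alpha$. The Poincar\'e pairing is
\begin{equation}\label{pair}
\eta(\phi,\phi')=\Tr(\phi\phi'/\Delta),\qquad \Delta=\sum_j\phi_j*\phi^j .
\end{equation}
The dual basis $\phi^j$ consists of classes with compact support, so $\Delta$ is polynomial in the equivariant parameters.

\subsection{The spectral curve}

Fix very general $\lambda,\mu\in\mathrm{Lie}\,\T$. Restricting the quantum cohomology at $t$ to the line $s\lambda+\mu$ gives a $\Lambda[s]$-algebra $A$ with basis $\phi_j$. The grading compactifies $\mathrm{Spec}(A\otimes K)$ to a finite flat cover $s:C\to\PP^1_K$, with $s_*\cO_C=\bigoplus_j\cO(-d_j)$. In particular $C$ is connected. Cohomology classes are functions on $C$, and we write $p$ for the function given by $D$.

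\begin{proposition}\label{curve}
The curve $C$ is smooth and is unramified over $\infty$. It has two ramification points $b$ for each edge. They are simple, and $s(b)\notin\C$. An ample $D$ has $dp(b)\ne0$. Each leg gives an unramified point $y$ with $w_y(s(y)\lambda+\mu)=0$, at which $u$ is regular. Finally
\begin{equation}\label{divD}
\mathrm{div}\,\Delta=\sum_bb+\sum_yy-n\sum_\alpha\infty_\alpha .
\end{equation}
\end{proposition}

\begin{proof}
By the localization theorem, at $Q=0$ the spectrum of $A$ has one line for each fixed point and one node for each edge. The leading coefficient in $s$ of the discriminant of $A$ is the discriminant at $\lambda$, which is a unit. So $C$ is unramified over $\infty$.

Fix a weight $w$, and use $w=w(s\lambda+\mu)$ as a coordinate on the line. By Hensel's lemma, $A\otimes\Lambda[[w]]$ is a product of algebras of rank one and of rank two. There is one factor of rank two for each edge with weight proportional to $w$. By a count of degrees, these factors, for all $w$, account for all roots of the discriminant.

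Let $\epsilon$ be an edge from $\alpha$ to $\alpha'$, with weight $w$ at $\alpha$. Let $\cJ_\alpha$ be the restriction to $\alpha$ of
\[
\cJ=e^{t/z}\Big(1+\sum_{\beta\ne0}Q^\beta\,\mathrm{ev}_*\frac{[\Mbar_{0,1}(X,\beta)]^{\mathrm{vir}}}{z(z-\psi)}\Big).
\]
Virtual localization gives the following facts, as in \cite[section 3]{Gi}. The coefficients in the bracket are rational in $z$. Their nonzero poles are at $z=-w'/k$, where $k\ge1$ and $w'$ is the weight at $\alpha$ of an edge $\epsilon'$. Such a pole occurs only in terms divisible by $Q^{k\epsilon'}$. After expansion at $z=0$ we have $u_\alpha=[z^{-1}]\log\cJ_\alpha$. Moreover the expansion at $z=\infty$ has coefficients in $H^*_\T(X)$. So $\cJ_\alpha$ has no pole along $w=0$, and $\cJ_\alpha=\cJ_{\alpha'}$ there.

Modulo $Q^\epsilon$, no pole tends to $z=0$ as $w\to0$. Hence, modulo $Q^\epsilon$, the series $u_\alpha$ and $u_{\alpha'}$ are regular and equal at $w=0$. In the coefficient of $Q^\epsilon$, the only pole that tends to $0$ comes from the curve $\epsilon$ itself. This curve contributes
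\[
\frac{c_\alpha}{z(z+w)}\ \text{ at }\alpha,\qquad\frac{c_{\alpha'}}{z(z-w)}\ \text{ at }\alpha',\qquad c_\alpha=\frac{e(N_{\epsilon/X}|_\alpha)}{e(H^\bullet(\epsilon,N_{\epsilon/X}))}.
\]
At $w=0$ we have $c_\alpha=c_{\alpha'}\ne0$. So the coefficient of $Q^\epsilon$ in $u_\alpha-u_{\alpha'}$ is $2c_\alpha/w+O(1)$.

An ample $D$ generates the factor of rank two, because $D|_\alpha-D|_{\alpha'}=(D\cdot\epsilon)w$. The discriminant of this factor is $(p_\alpha-p_{\alpha'})^2\in\Lambda[[w]]$. By the previous paragraph,
\[
(p_\alpha-p_{\alpha'})^2=\text{unit}\cdot(w^2+Q^\epsilon\cdot\text{unit}).
\]
Its Weierstrass polynomial has two distinct roots, and neither lies in $\C$. This proves the assertions on smoothness and ramification.

A leg at $\alpha$ with weight $w$ gives a factor of rank one, and hence a point $y$ over $w=0$. There $p_\alpha\in\Lambda[[w]]$ for all $D$, so $u_\alpha$ is regular. The pairing $\eta$ has at most a simple pole at $w=0$, so $w/\Delta_\alpha\in\Lambda[[w]]$. This element is a unit, since it equals $w/e(T_\alpha X)$ at $Q=0$. So $\Delta$ has a simple zero at $y$.

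The matrix of $\eta$ has entries in $\C(s)$, so it is regular and invertible at $s(b)\notin\C$. By (\ref{pair}), $1/\Delta$ generates the inverse different there, and $\Delta$ has a simple zero at $b$. We have found $n$ zeros for each fixed point. The only poles of $\Delta$ have order $n$ and lie over $\infty$, so there are no further zeros.
\end{proof}

Near $b$ we use the coordinate $\zeta=\sqrt{s-s(b)}$. For general $D$ we have $\delta s(b)\ne0$ and $dp(b)\ne0$. We put
\begin{equation}\label{kappa}
\kappa_b=\frac1{\delta s(b)}\,\frac{d\Delta}{d\zeta}(b)\,\frac{dp}{d\zeta}(b).
\end{equation}
Lemma \ref{local} shows that $\kappa_b$ does not depend on $D$.

\subsection{Givental's formula}

Let $Y$ be the matrix whose entry $(\alpha,j)$ is the value of $\phi_j$ on the sheet $\alpha$. Put $M=dY\,Y^{-1}$, a matrix of one-forms on the base of the big quantum cohomology. There is a symmetric matrix $R$, with diagonal entries $r_\alpha$, such that
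\begin{gather}
M_{\alpha\alpha}=\tfrac12\,d\log\Delta_\alpha,\qquad M_{\alpha\alpha'}=(\Delta_\alpha/\Delta_{\alpha'})^{1/2}R_{\alpha\alpha'}(du_{\alpha'}-du_\alpha)\quad(\alpha\ne\alpha'),\label{G1}\\
dr_\alpha=\sum_{\alpha'}R_{\alpha\alpha'}^2(du_{\alpha'}-du_\alpha),\label{G2}\\
dF_1=\sum_\alpha\Big(\frac1{48}\,d\log\Delta_\alpha+\frac12\,r_\alpha du_\alpha\Big).\label{G3}
\end{gather}
Here $F_1$ is the genus one potential on the same base. The first two lines are \cite[proposition 1.1]{Gi}. Formula (\ref{G3}) is proved in \cite{Gi} for compact manifolds and concave bundle spaces. In the form stated, with no normalization of $r_\alpha$ prescribed, it holds for every semisimple cohomological field theory with unit \cite{DZ,Te}.

\section{The Mumford form of a branched cover}

\subsection{Definition}

For a smooth proper family of connected curves, Mumford's isomorphism in Deligne's form \cite{De} is a functorial isomorphism
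\[
\fM:\langle\omega,\omega\rangle\longrightarrow\big(\det H^0(\omega)\big)^{\otimes12}.
\]
Here $\langle\ ,\ \rangle$ is the Deligne pairing. It is generated by symbols $\langle l,l'\rangle$ of rational sections with disjoint divisors, subject to $\langle l,fl'\rangle=f(\mathrm{div}\,l)\langle l,l'\rangle$ and the symmetric rule. We use the following theorem \cite{Sa,Er}. For a proper flat family over a disc, with smooth total space, special fibre $C_0$ and smooth general fibre $C_1$,
\begin{equation}\label{saito}
\mathrm{ord}_0\,\fM=\chi(C_0)-\chi(C_1).
\end{equation}

Let $\varpi$ be a rational differential with divisor $\sum k_o\,o$, and fix a local parameter $\xi_o$ at each point $o$ of this divisor. Choose a rational function $f$ with leading term $\xi_o^{-k_o}$ at every such point. The element $\langle\varpi,\varpi\rangle:=\langle\varpi,f\varpi\rangle$ is independent of $f$. Write $g_o$ for the leading coefficient of a function $g$ in $\xi_o$. Weil reciprocity gives
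\begin{equation}\label{rule}
\langle g\varpi,g\varpi\rangle=\pm\langle\varpi,\varpi\rangle\prod_og_o^{\,\mathrm{ord}_o(\varpi)+\mathrm{ord}_o(g\varpi)} .
\end{equation}

Now let $s:C\to\PP^1$ be a connected cover with simple ramification points, unramified over $\infty$. Let $\phi_0=1,\phi_1,\dots$ be functions that give a splitting $s_*\cO_C=\bigoplus\cO(-d_j)$. Define $Y$ as in section 2.3. Let $Y_\infty$ be the invertible matrix of the values of $\phi_js^{-d_j}$ over $\infty$.

Let $\psi^j$ be the basis dual to $\phi_j$ for the trace form. The differentials
\begin{equation}\label{basis}
s^k\psi^jds,\qquad0\le k\le d_j-2,
\end{equation}
form a basis of $H^0(\omega_C)$. Up to sign, it is Serre dual to the basis $\phi_js^{-k-1}$ of $H^1(\cO_C)$. Let $\mathbf e$ be the wedge product of (\ref{basis}). We use the local parameters $\zeta$ at ramification points, $s-s(o)$ at other finite points, and $1/s$ over $\infty$. Define $\fm(\varpi)$, up to sign, by
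\begin{equation}\label{mdef}
\fM\langle\varpi,\varpi\rangle=\fm(\varpi)\,\mathbf e^{\otimes12}.
\end{equation}

\subsection{Comparison with the Bergman tau function}

In this subsection we work over $\C$. Choose a symplectic basis of $H_1(C)$. Let $B$ be the Bergman bidifferential with zero $a$-periods, and write
\[
B_b=\frac{B(\cdot,b)}{d\zeta(b)}=\Big(\frac1{\zeta^2}+\frac{S_b}6+O(\zeta)\Big)d\zeta .
\]
The Bergman tau function satisfies $d\log\tau=-\frac1{12}\sum_bS_b\,d\,s(b)$. Let $\Pi$ be the determinant of the $a$-periods of (\ref{basis}). The next lemma is the version for sections of the agreement between the divisor class formulae of \cite{KKZ} and \cite{GK}.

\begin{lemma}\label{tau}
The function $\fm(ds)\,\Pi^{12}\tau^{-12}$ is locally constant.
\end{lemma}

\begin{proof}
Let $\Phi$ be its square. It does not depend on the $\phi_j$. By \cite[theorem 1, lemmas 2 and 4]{KKZ}, where $\tau^{24}$ is called $\tau$, the function $\Phi$ is single valued, holomorphic and nowhere zero on the Hurwitz space of covers with $k$ distinct ordered finite branch values. It is also homogeneous under scaling of $s$. Let $\overline{\mathcal H}$ be the normalization of $\C^k$ in this space.

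Let two branch values approach each other, at distance $\varepsilon$. The monodromy around the pair is trivial, a $3$-cycle, or a product of two disjoint transpositions. By \cite[theorem 2]{KKZ}, in a homology basis adapted to the degeneration, $\tau^{24}$ has the order of $\varepsilon^6$, $\varepsilon^{2/3}$ or $1$ respectively. The wedge product of the normalized differentials generates the determinant line in the limit. So we can compute the order of $\fm(ds)\Pi^{12}$ from (\ref{saito}) and (\ref{rule}).
\begin{itemize}
\item In the first case the local model is $\xi^2=s^2-c$, with $c\asymp\varepsilon^2$, and $ds/\xi$ generates $\omega$. The leading coefficient of $\xi$ at each of the two ramification points has the order of $c^{1/4}$. With (\ref{saito}) we get $c^{1/2}\cdot c\asymp\varepsilon^3$.
\item In the second case the local model is $s=\xi^3-c\xi$, with $c\asymp\varepsilon^{2/3}$, and the curve stays smooth. The two leading coefficients of $ds/d\xi$ have the order of $c^{1/4}$. We get $c^{1/2}\asymp\varepsilon^{1/3}$.
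\item In the third case nothing degenerates.
\end{itemize}
By normality, $\Phi$ extends to a nowhere zero holomorphic function on $\overline{\mathcal H}$. Every orbit of the scaling tends to the finite fibre over $0\in\C^k$. Hence $\Phi$ has degree zero and is locally constant. By continuity the conclusion includes covers with several simple ramification points in one fibre.
\end{proof}

\subsection{The variation formula}

Let the cover and the $\phi_j$ be defined over $K$. Near a finite point $s_0$ we can write
\begin{equation}\label{YZV}
Y=ZV .
\end{equation}
Here $V$ is invertible over $K[[s-s_0]]$, and $Z$ is block diagonal. It has a block $(1)$ for each unramified point, and a block $\left(\begin{smallmatrix}1&\zeta\\1&-\zeta\end{smallmatrix}\right)$ for each ramification point. Let $\gamma_{ij}(b)$, $i,j\in\{0,1\}$, be the values at $\zeta=0$ of the diagonal block of $\delta V\,V^{-1}$ that belongs to $b$.

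\begin{proposition}\label{var}
We have
\[
\sum_b\gamma_{11}(b)=2\,\delta\log\det Y_\infty+\frac16\,\delta\log\fm(ds).
\]
\end{proposition}

\begin{proof}
The data are defined over a finitely generated extension of $\C$, and both sides are linear in $\delta$. So it suffices to treat a holomorphic family. Put $\nu_b=\delta s(b)$, $\mathsf d=\mathrm{diag}(d_j)$ and $U=Y_\infty^{-1}\delta Y_\infty$. Define $\gamma'_{ij}(b)$ in the same way as $\gamma_{ij}(b)$, with $\partial_s$ in place of $\delta$.

First apply the residue theorem to $\tr(Y^{-1}\partial_sY\cdot Y^{-1}\delta Y)\,ds$; compare \cite{IP}. On the block of $b$ we have $Z^{-1}\partial_sZ=\mathrm{diag}(0,1)/2\zeta^2$ and $\delta Z=-\nu_b\,\partial_sZ$. We obtain
\begin{equation}\label{v1}
\tfrac12\sum_b\big(\gamma_{11}(b)-\nu_b\gamma'_{11}(b)\big)=\tr(\mathsf dU).
\end{equation}

Next we compute $\delta\log\Pi$. For a holomorphic differential $\omega$, write $\omega(b)=(\omega/d\zeta)(b)$. Since $\delta\zeta=-\nu_b/2\zeta$, the differential
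\[
\delta\omega-\tfrac12\sum_b\nu_b\,\omega(b)B_b
\]
is holomorphic, and its $a$-periods are the derivatives of those of $\omega$. Apply this operation to the basis (\ref{basis}). The trace of the resulting matrix is $\delta\log\Pi$. The coefficient of $s^k\psi^jds$ in a holomorphic differential $\omega$ is $[s^k]\Tr(\phi_j\omega/ds)$, and we take this coefficient termwise in expansions at $s=\infty$.

The terms $\delta\omega$ contribute $-\tr((\mathsf d-1)U)$ to the trace. Here we use $U_{00}=0$.

For the other terms, the function $\Tr(\phi_jB_b/ds)$ is $O(s^{d_j-2})$ at infinity, and its only finite pole is at $s(b)$. So the value at $s(b)$ of its polynomial part is the constant term of its Laurent expansion at $s(b)$. Therefore $b$ contributes $-\nu_b/2$ times the constant term of $\Tr(\varphi_bB_b/ds)$, where $\varphi_b=\sum_j(\psi^jds)(b)\,\phi_j$.

The numbers $(\psi^jds)(b)$ form the column of $V(s(b))^{-1}$ with index $1$ in the block of $b$. Hence
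\[
\varphi_b=\zeta+\gamma'_{01}\zeta^2+\gamma'_{11}\zeta^3+O(\zeta^4)
\]
near $b$, and $\varphi_b=O(s-s(b))$ at the other points of the fibre. The constant term is thus $\gamma'_{11}(b)+S_b/6$. Using (\ref{v1}), we find
\[
\delta\log\Pi=-\tr((\mathsf d-1)U)-\tfrac12\sum_b\nu_b\Big(\gamma'_{11}(b)+\frac{S_b}6\Big)
=\delta\log\det Y_\infty-\tfrac12\sum_b\gamma_{11}(b)+\delta\log\tau .
\]
The proposition follows from lemma \ref{tau}.
\end{proof}

\section{Genus one Gromov-Witten invariants of Calabi-Yau GKM manifolds}

We return to the spectral curve of $X$. The term $\sum r_\alpha p_\alpha$ of Givental's formula will be computed by the residue theorem for the differential $r\,dp$ on $C$. Both sides of the derivative of (\ref{mainA}) are linear in $D$, so we may take $D$ general.

\subsection{The poles of $r$}

\begin{lemma}\label{poles}
The $r_\alpha$ are the branches of a rational function $r$ on $C$. It is $O(1/s)$ over $\infty$, and its poles lie among the points $b$ and $y$. Near $y$,
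\begin{equation}\label{ry}
r=-\frac1{12\,w_y(\lambda)(s-s(y))}+O(1).
\end{equation}
Near $b$, denote the two sheets by $\pm$ and evaluate $M$ on $\delta$. Then
\begin{equation}\label{rb}
\delta r_+=\frac{M_{+-}M_{-+}}{p_+-p_-}+O(\zeta^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak F=\sum_\beta Q^\beta\mathrm{ev}_*[\Mbar_{1,1}(X,\beta)]^{\mathrm{vir}}\in H_\T^{2n-2}(X)\otimes\Lambda$. By (\ref{G3}),
\begin{equation}\label{rform}
r_\alpha=\frac{2\mathfrak F_\alpha}{\Delta_\alpha}-\frac1{24}\frac{\partial}{\partial u_\alpha}\log\prod_{\alpha'}\Delta_{\alpha'} .
\end{equation}
The product is the discriminant of the big quantum cohomology, divided by $\det\eta$. So the second term is a rational function on $C$ with poles only over the branch values. Hence $r$ is rational, and its poles lie at the points $y$ or over the branch values. It is $O(1/s)$ by homogeneity.

Let $o\in C$ lie over a finite point $s_0$, and let $e\in A\otimes K[[s-s_0]]$ be its idempotent. Let $\alpha$ be a sheet through $o$. By (\ref{G1}), the part of (\ref{G2}) that comes from the sheets $\alpha'$ not passing through $o$ is
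\begin{equation}\label{off}
\sum_{\alpha'}M_{\alpha\alpha'}(e)\,M_{\alpha'\alpha}(\delta).
\end{equation}
The first order deformations of $A\otimes K[[s-s_0]]$ in the directions $e$ and $\delta$ are regular in $s$. So they still split according to the points over $s_0$. It follows that the off-diagonal blocks of $M(e)$ and $M(\delta)$ are those of matrices $Z\cdot(\text{regular})\cdot Z^{-1}$. Thus (\ref{off}) is a diagonal entry of a regular matrix conjugated by the block of $Z$ at $o$. It is regular if $o$ is unramified, and it is $O(\zeta^{-1})$ otherwise. This proves (\ref{rb}), and shows that $\delta r$ is regular at every finite unramified point.

If $s_0\notin\C$, a general $\delta$ raises the order of any pole over $s_0$. So $r$ is regular at the unramified points over the branch values. At $y$ the pole of (\ref{rform}) is simple, and $w_yr$ has the value $2w_y\mathfrak F/\Delta\in\Lambda$. This value is killed by all $\delta$, so it can be computed at $Q=0$. There $\mathfrak F=-c_{n-1}(X)/24$ and $\Delta=c_n(X)$, which gives $-1/12$.
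\end{proof}

\subsection{The contribution of a ramification point}

Let $\Delta_b$ and $\Delta_y$ be the leading coefficients of $\Delta$ at $b$ and $y$. Its leading coefficient at $\infty_\alpha$ is $\Delta_\alpha(\lambda)$.

\begin{lemma}\label{local}
The element $\kappa_b$ is independent of $D$, and
\[
\Res_b\,r\,dp=-\frac12\gamma_{11}(b)+\frac1{12}\,\delta\log\Delta_b+\frac1{24}\,\delta\log\kappa_b+\frac18\Res_b\big(\delta\log\Delta\cdot d\log\Delta\big).
\]
\end{lemma}

\begin{proof}
Put $\nu=\delta s(b)$. From (\ref{YZV}) and $\delta\zeta=-\nu/2\zeta$ we get
\begin{align*}
M_{++}&=-\frac\nu{4\zeta^2}+\frac{\gamma_{01}}{2\zeta}+\frac{\gamma_{00}+\gamma_{11}}2+O(\zeta),\\
M_{+-}&=\frac\nu{4\zeta^2}-\frac{\gamma_{01}}{2\zeta}+\frac{\gamma_{00}-\gamma_{11}}2+O(\zeta),
\end{align*}
and $M_{-+}(\zeta)=M_{+-}(-\zeta)$. Hence
\begin{equation}\label{MM}
M_{+-}M_{-+}=\frac{\nu^2}{16\zeta^4}+\frac{\nu c}{\zeta^2}+O(1),\qquad c=\frac{\gamma_{00}-\gamma_{11}}4-\frac{\gamma_{01}^2}{4\nu}.
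\end{equation}

Write $\log\Delta=\log(\Delta_b\zeta)+l_1\zeta+l_2\zeta^2+\cdots$. The identity $M_{++}=\frac12\delta\log\Delta$ gives
\[
\gamma_{01}=-\tfrac12\nu l_1,\qquad\gamma_{00}+\gamma_{11}=\delta\log\Delta_b-\nu l_2 .
\]
Also $\Res_b(\delta\log\Delta\cdot d\log\Delta)=\delta\log\Delta_b-2\nu l_2-\frac12\nu l_1^2$. Therefore
\begin{equation}\label{c}
c=-\frac12\gamma_{11}+\frac18\,\delta\log\Delta_b+\frac18\Res_b(\delta\log\Delta\cdot d\log\Delta).
\end{equation}

Write $p=\sum p_k\zeta^k$. The derivation $\delta$ raises the order of a pole at $b$ by two. So (\ref{rb}) and (\ref{MM}) show that $r=r_3\zeta^{-3}+r_2\zeta^{-2}+r_1\zeta^{-1}+O(1)$. The coefficients of $\zeta^{-5}$, $\zeta^{-4}$ and $\zeta^{-3}$ in (\ref{rb}) give
\[
r_3p_1=\frac\nu{48},\qquad r_2=0,\qquad\delta r_3+\frac{\nu r_1}2=\frac{\nu c}{2p_1}-\frac{\nu^2p_3}{32p_1^2}.
\]
The first equation says that $\kappa_b=\Delta_b/(48r_3)$, which is independent of $D$. The three equations together give
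\[
\Res_b\,r\,dp=r_1p_1+3r_3p_3=c-\frac1{24}\,\delta\log r_3 .
\]
Now substitute (\ref{c}) and $r_3=\Delta_b/(48\kappa_b)$.
\end{proof}

\subsection{Summing the contributions}

\begin{proof}[Proof of theorem \ref{A}]
Put $L_b=\sum_b\log\Delta_b$, $L_y=\sum_y\log\Delta_y$ and $L_\infty=\sum_\alpha\log\Delta_\alpha(\lambda)$.

The residue of $r\,dp$ at $\infty_\alpha$ is $-r_\alpha(\lambda)p_\alpha(\lambda)$. By (\ref{ry}), its residue at $y$ is $-\delta\partial_su(y)/(12w_y(\lambda))$. By (\ref{divD}) and the residue theorem,
\[
\sum_b\Res_b(\delta\log\Delta\cdot d\log\Delta)=\delta(nL_\infty-L_y).
\]
So (\ref{G3}) and lemma \ref{local} give
\[
48\,\delta F_1(\lambda)=-12\sum_b\gamma_{11}(b)+\delta\Big(2L_b+\sum_b\log\kappa_b+(3n+1)L_\infty-3L_y-\sum_y\frac{2\,\partial_su(y)}{w_y(\lambda)}\Big).
\]
By (\ref{pair}) we have $2\,\delta\log\det Y_\infty=\delta L_\infty$. Apply proposition \ref{var}, and then (\ref{rule}) with $ds=\Delta\varpi$. This gives
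\[
-12\sum_b\gamma_{11}(b)=-12\,\delta L_\infty-2\,\delta\big(\log\fm(\varpi)+L_b-L_y+(n-4)L_\infty\big).
\]
The terms $L_b$ cancel. The total coefficients of $L_\infty$ and $L_y$ are $n-3$ and $-1$. Since $\Res_y\varpi=1/\Delta_y$, we obtain (\ref{mainA}).
\end{proof}

\section{Genus one Gromov-Witten invariants of toric Calabi-Yau manifolds}

In this section $\equiv$ denotes equality up to an affine linear function of the $\log a_i$. We adjoin the $a_i$ to $K$.

Let $S=\bigoplus S_p$ be the semigroup ring of the cone over $P$, graded by $h$. It is normal and Cohen-Macaulay, and it is generated in degree one. Let $\bP=\mathrm{Proj}\,S$ and $L=\cO_\bP(1)$. For a face $\Gamma$, let $\bP_\Gamma\subset\bP$ be the corresponding toric subvariety.

After rescaling $\lambda$ and translating $s$, we may assume that $h(\lambda)=1$ and $h(\mu)=0$. Complete $e_1=\lambda$, $e_2=\mu$ to a basis of $\mathsf N_\C$ by general vectors $e_3,\dots,e_n\in\ker h$. Let $\chi_1=h,\chi_2,\dots,\chi_n$ be the dual basis, and put $\theta_jx^c=\chi_j(c)x^c$.

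\subsection{Some properties of the hypergeometric determinants}

Let $f=\sum a_ix^{v_i}$ and $f_j=\theta_jf$. We use the genus zero mirror theorem \cite{Gi}, \cite[theorems 1.1 and 1.2]{CCIT} in the following form. Under the mirror map, $I$ is the $J$-function at $z=1$. There is an isomorphism $\Theta$ of graded algebras from $S\otimes K$ to the equivariant quantum cohomology, such that
\[
\Theta(x^{v_i})=\frac{\partial t}{\partial a_i},\qquad\Theta(f_j)=\chi_j .
\]
It identifies the residue pairing with the Poincar\'e pairing. Hence, with $H=\det(\theta_jf_i)_{1\le i,j\le n}$,
\begin{equation}\label{toricC}
C=\{f_3=\dots=f_n=0\}\subset\bP,\qquad s=f_1/f_2,\qquad\Delta=\mathrm{const}\cdot H/f_2^n .
\end{equation}
Consequently $\varpi$ is a constant multiple of the Poincar\'e residue of
\begin{equation}\label{poinc}
\frac{f_2^{\,n-2}\,\Omega}{f_3\cdots f_n},
\end{equation}
where $\Omega$ is the invariant volume form on the torus of $\bP$.

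Fix constant bases of the spaces $H^\bullet(\bP,L^i)$. The Koszul resolution of $\cO_C$ then gives a generator $\mathbf k_j$ of $\det R\Gamma(C,L^j)$ for each $j\in\mathbb Z$. In particular $\mathbf k_0$ generates $\det H^0(\omega_C)$.

\begin{lemma}\label{koszul}
We have $\log(\mathbf k_0/\mathbf e)\equiv-\sum_{p=2}^{n-1}(p-1)\log(J_pE_P)$.
\end{lemma}

\begin{proof}
Let $\Theta_p$ be the determinant of $\Theta:S_p\to H_\T^{2p}(X)$. Let $\mathcal S=1+O(1/z)$ be the solution operator of the quantum differential equation, with $\cJ=\mathcal S(1)$. If $h(c)=p$, then
\[
z^p\partial^c\cJ=\mathcal S\big(\Theta(x^c)+\text{a polynomial in $z$ without constant term}\big).
\]
By homogeneity, at $z=1$ the operator $\mathcal S-1$ raises cohomological degree, while the polynomial has cohomological degree less than $2p$. So the matrix that defines $W_p$ is a product of two block triangular matrices, and $W_p=\Theta_0\cdots\Theta_p$. Hence
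\[
J_p=\prod_k\Theta_{p-k}^{(-1)^k\binom nk}
\]
is the determinant of $\Theta$ on the degree $p$ part of the Koszul complex of $f_1,\dots,f_n$. The target of this map is the Koszul complex of $\chi_1,\dots,\chi_n$, which has constant coefficients.

The determinant of the cohomology of the Koszul complex of $n$ sections of $L$ is their resultant, for every twist. Indeed, its divisor is the reduced resultant hypersurface; see \cite[chapter 3]{GKZ}. For $p\ge n$ there is no higher cohomology, so $J_p=\mathrm{const}/E_P$.

The splitting $s_*L^j=\bigoplus_i\cO(j-d_i)$ gives a second generator $\mathbf e_j$ of $\det R\Gamma(C,L^j)$, with $\mathbf e_0=\pm\mathbf e$. Put $\rho_j=\log(\mathbf k_j/\mathbf e_j)$. For large $j$, apply $\Theta$ to the Koszul complex of $f_3,\dots,f_n$. This gives
\[
\rho_j\equiv\sum_{p\le j}(j-p+1)\log J_p\equiv\sum_{p=0}^{n-1}(j-p+1)\log(J_pE_P)-\binom{j+2}2\log E_P .
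\]
The Koszul complex of $f_1,f_2$ on $C$ gives $\rho_j-2\rho_{j-1}+\rho_{j-2}\equiv-\log E_P$ for all $j$. So the last expression for $\rho_j$ holds for all $j$. Put $j=0$ and use $J_0=1$.
\end{proof}

\subsection{The Mumford form of a complete intersection curve}

In this subsection $f_1,\dots,f_n\in S_1$ are independent. Define $C$ and $\varpi$ by (\ref{toricC}) and (\ref{poinc}).

For each facet choose $m_F\in\mathsf N$ with $\ell_F(m_F)=1$ and $h(m_F)=0$. We use the local parameter $f_2/f_1$ at the zeros of $f_2$, and $x^{m_F}$ at the points of $C\cap\bP_F$. With these parameters, the equation $\fM\langle\varpi,\varpi\rangle=\fm_0\,\mathbf k_0^{\otimes12}$ defines a rational function $\fm_0$ on $S_1^n$. Put
\[
H'=\det(\theta_jf_i)_{i,j\ge2},\qquad H''=\det(\theta_jf_i)_{i,j\ge3},
\]
and define the resultants
\begin{gather*}
\cR_P=\Rst_\bP(f_1,\dots,f_n),\quad\cR_F=\Rst_{\bP_F}(f_2,\dots,f_n),\quad\cR_G=\Rst_{\bP_G}(f_3,\dots,f_n),\\
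\cT_F=\Rst_{\bP_F}(H'',f_3,\dots,f_n),\\
\cD=\Rst_{\bP\times\PP^{n-3}}\Big(f_3,\dots,f_n,\ \sum_{i\ge3}\xi_i\theta_2f_i,\ \dots,\ \sum_{i\ge3}\xi_i\theta_nf_i\Big),
\end{gather*}
where $\xi_3,\dots,\xi_n$ are coordinates on $\PP^{n-3}$. For $G=F\cap F'$, write $\ell_{i-1}+\ell_{i+1}=q_i\ell_i$ for $1\le i\le k$, and put
\[
\nu_G=3(k+1)-\sum_iq_i-\ell_1(m_F)-\ell_k(m_{F'}).
\]

\begin{proposition}\label{ci}
We have
\[
\fm_0=\mathrm{const}\cdot\frac{\cD}{\prod_F\cT_F}\cdot\cR_P^{(n-2)^2}\prod_F\cR_F^{-2(n-2)}\prod_G\cR_G^{\nu_G}.
\]
\end{proposition}

\begin{proof}
It suffices to compare the divisors on a general line in $S_1^n$. Let $c$ be a coordinate on the line. Let $\widetilde\bP\to\bP$ be a toric resolution with boundary $\widetilde D$. We use the subdivisions $\ell_i$ that it induces.

The equations $f_3=\dots=f_n=0$ cut out a smooth surface $\mathcal C\subset\widetilde\bP\times\C$, transversal to the toric strata. It lies over the orbits of $\bP$ of codimension at most two. Since $\bP$ has rational singularities, $\mathbf k_0$ generates the determinant line on the whole line. We have
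\[
\mathrm{div}\,\varpi=(n-2)\{f_2=0\}-\widetilde D .
\]

Let $k_\Sigma\Sigma$ be the horizontal components of $\mathrm{div}\,\varpi$, with the chosen parameters $\xi_\Sigma$, and let $D^{\mathrm v}$ be its vertical part. The order of $\langle\varpi,\varpi\rangle$ at a fibre is the intersection number
\begin{equation}\label{int}
\sum_\Sigma k_\Sigma\,\Sigma\cdot(\mathrm{div}\,\varpi-k_\Sigma\,\mathrm{div}\,\xi_\Sigma)+D^{\mathrm v}\cdot\mathrm{div}\,\varpi,
\end{equation}
taken in that fibre. The order of $\fM$ is given by (\ref{saito}). The order of a resultant is the length of the scheme of common zeros. For $\cD$ this is the scheme of logarithmic critical points of $c$, on the image of $\mathcal C$ in $\bP\times\C$.

All these orders are sums of local contributions. By Kleiman's transversality theorem, only the events in the following table contribute.
\[
\begin{array}{l|cccc}
&\fM&\langle\varpi,\varpi\rangle&\cD&\prod\cT_F\\\hline
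\text{a node of $C$ in the torus}&1&0&1&0\\
\text{a simple tangency with }\bP_F&0&0&1&1\\
\cR_P=0&0&(n-2)^2&0&0\\
\cR_F=0&0&-2(n-2)&0&0\\
\cR_G=0&l+k-1&\nu_G-k-1&l&2
\end{array}
\]
The first two rows follow from the local models $c=\xi\xi'$, and $c=\xi+\xi'^2$ with boundary $\{\xi=0\}$. In the third row the curve $\{f_2=0\}$ meets the pole of its parameter $f_2/f_1$. In the fourth row it meets $\bP_F$. In both cases the entry follows from (\ref{int}).

In the last row, the image of $\mathcal C$ is locally the toric surface transversal to $\bP_G$, and $c$ is a general element of its maximal ideal. Let $l$ be the length of the logarithmic critical scheme. The part of the Milnor fibre inside the torus has Euler characteristic $-l$. On $\C^2$ this follows from Milnor's formula, applied to the function and to its restrictions to the axes. The general case follows from a finite toric cover by $\C^2$, which multiplies both numbers by its degree.

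The Milnor fibre also has one point on each axis. The corresponding part of the special fibre of $\mathcal C$ retracts to a chain of $k$ rational curves, or to a point if $k=0$. So (\ref{saito}) gives $(k+1)-(2-l)$.

The curves of the chain have self-intersections $-q_i$. So (\ref{int}) equals
\[
\big(1-\ell_1(m_F)\big)+\big(1-\ell_k(m_{F'})\big)+\sum_{i=1}^k(2-q_i)=\nu_G-k-1 .
\]
Finally $H''$ has a simple zero on each of the two axes. This proves the last row.

The order of $\fm_0$ is the sum of the first two columns, and the proposition follows.
\end{proof}

\subsection{Summing the contributions}

We return to $f_j=\theta_jf$. On $\bP_\Gamma$ the vector $\sum f_je_j$ lies in the span of $\Gamma$. Since the basis is general, $\cR_\Gamma$ is a nonzero constant times $E_\Gamma$ for $\Gamma=P,F,G$.

The function $\ell_F(s\lambda+\mu)$ vanishes on $\bP_F$. It is a local parameter at each point of $C\cap\bP_F$, because the branch values are not constant. So $C$ is transversal to $\bP_F$, and proposition \ref{ci} applies to $C$. The points of $C\cap\bP_F$ are poles of $\varpi$, so they are the points $y$ with $w_y=\ell_F$. The ramification points lie in the torus.

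\begin{lemma}\label{terms}
Normalize the points of $C$ by $f_2=1$. Then $\kappa_b=\mathrm{const}\cdot H'(b)$ and $\partial_su(y)\equiv-\log(x^\lambda)_y$. Here $\log(x^c)_y$ is the logarithm of the leading coefficient of $x^c$ in $s-s(y)$, extended linearly to $c\in\mathsf N_\C$.
\end{lemma}

\begin{proof}
For $\delta=a_i\partial/\partial a_i$ we have $p=a_ix^{v_i}$. Differentiate the equations $(f_1,\dots,f_n)=(s,1,0,\dots,0)$ by $\delta$ and by $\partial_s$. Since the matrix $(\theta_jf_i)$ is symmetric, we get
\[
\partial_sp=-\delta\log x^\lambda,\qquad\partial_s\log x^\lambda=H'/H .
\]
At $y$, the first identity gives the second assertion. At $b$, the polar parts of the two identities give
\[
\frac1{\delta s(b)}\frac{dp}{d\zeta}=\frac{d\log x^\lambda}{d\zeta}=\frac{2H'}{dH/d\zeta},
\]
which is the first assertion.
\end{proof}

\begin{lemma}\label{sym}
We have $\Rst_\bP(H'',H',f_3,\dots,f_n)=\mathrm{const}\cdot\cD^2$.
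\end{lemma}

\begin{proof}
Both sides make sense when $(\theta_jf_i)_{i,j\ge2}$ is replaced by an arbitrary symmetric matrix of sections of $L$, independent of $f_3,\dots,f_n$. For a symmetric matrix, $H'=H''=0$ if and only if the rows $3,\dots,n$ are linearly dependent. So both sides vanish on the same hypersurface. It is irreducible, being the image of a vector bundle over $\bP\times\PP^{n-3}$. The degrees in $f_3$ of the left side and of $\cD$ are $(n-1)(n-2)L^{n-1}$ and $\binom{n-1}2L^{n-1}$. This determines the exponent.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
We evaluate the terms of (\ref{mainA}) by the Poisson formula and the multiplicativity of resultants. Put $\cD_\infty=\Rst_\bP(H',f_2,\dots,f_n)$. Since $\theta_1f_i=f_i$, on $C$ we have $H=f_1H'-f_2^2H''$. With lemma \ref{sym} this gives, up to constant factors,
\[
\Rst_\bP(H,f_2,f_3,\dots,f_n)=E_P\cD_\infty,\qquad\Rst_\bP(H,H',f_3,\dots,f_n)=\cD_\infty^2\cD^2 .
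\]

At a point $y\in C\cap\bP_F$ we have $\sum_j\ell_F(e_j)\theta_j=0$. So both $H'/f_2^{n-1}$ and $1/\Res_y\varpi$ are constant multiples of $H''/f_2^{n-2}$. The product of the latter over $C\cap\bP_F$ is a constant times $\cT_F/E_F^{n-2}$. The zeros of $H$ on $C$ are the points $b$ and $y$. Hence, by lemma \ref{terms},
\begin{align}
\sum_\alpha\log\Delta_\alpha(\lambda)&\equiv\log\cD_\infty-(n-1)\log E_P,\label{s1}\\
\sum_b\log\kappa_b+\sum_y\log\Res_y\varpi&\equiv2\log\cD-(n-3)\log\cD_\infty-(n-1)\log E_P\nonumber\\
&\qquad-2\sum_F\big(\log\cT_F-(n-2)\log E_F\big).\label{s2}
\end{align}

Changing the parameter at $y$ from $s-s(y)$ to $x^{m_F}$ divides $\langle\varpi,\varpi\rangle$ by $(x^{m_F})_y$. Put $c_F=\lambda/\ell_F(\lambda)-m_F\in\ker\ell_F$. By lemmas \ref{koszul} and \ref{terms},
\begin{multline}\label{s3}
-2\log\fm(\varpi)-\sum_y\frac{2\,\partial_su(y)}{w_y(\lambda)}\\
\equiv24\sum_{p=2}^{n-1}(p-1)\log(J_pE_P)-2\log\fm_0+2\sum_F\sum_{y\in\bP_F}\log x^{c_F}(y).
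\end{multline}

For $c\in\mathsf N\cap\ker\ell_F$, the function $x^c/f_2^{h(c)}$ on $\bP_F$ has order $\ell_1(c)$ along $\bP_G$. Here the rays for $G\subset F$ are numbered from $\ell_0=\ell_F$. By linearity in $c$,
\begin{equation}\label{s4}
\sum_{y\in\bP_F}\log x^{c_F}(y)\equiv\sum_{G\subset F}\Big(\frac{\ell_1(\lambda)}{\ell_F(\lambda)}-\ell_1(m_F)\Big)\log E_G-\frac{h(\lambda)}{\ell_F(\lambda)}\log E_F .
\end{equation}

Insert (\ref{s1})--(\ref{s4}) and proposition \ref{ci} into (\ref{mainA}). The resultants $\cD$, $\cD_\infty$ and $\cT_F$ cancel, and so do the terms that contain $m_F$. Note that
\[
\sigma_G=3(k+1)-\sum_iq_i-\frac{\ell_1}{\ell_0}-\frac{\ell_k}{\ell_{k+1}} .
\]
What remains is
\begin{multline}\label{final}
48F_1(\lambda)\equiv24\sum_{p=2}^{n-1}(p-1)\log(J_pE_P)-(n-2)(3n-5)\log E_P\\
+\sum_F\Big(6(n-2)-\frac{2h(\lambda)}{\ell_F(\lambda)}\Big)\log E_F-2\sum_G\sigma_G(\lambda)\log E_G .
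\end{multline}
The total coefficient of $\log E_P$ is $12(n-1)(n-2)-(n-2)(3n-5)=(n-2)(9n-7)$.

Substitute the mirror map into the first term of (\ref{F1}). This gives (\ref{mainB}) up to an affine linear function of the $\log a_i$. Both sides of (\ref{mainB}) are power series without constant term, so this function is zero. The coefficients are rational in $\lambda$, so the identity holds for all $\lambda$ where it is defined.
\end{proof}

\appendix
\section{Two examples}

\subsection*{Split bundles over projective spaces}

Let $X=\mathrm{Tot}\big(\bigoplus_{k=1}^l\cO(-a_k)\to\PP^{r-1}\big)$ with $a_k>0$ and $\sum a_k=r$, so that $n=r+l-1$. In this example $a_k$ denotes a degree, and we use the notation $q=e^t$, $T$, $I_p$ of \cite{Hu}. The proper faces of $P$ are unimodular simplices. So $\bar E_F=\bar E_G=1$, and $\bar E_P=1-\prod(-a_k)^{a_k}q$.

The ring $S$ is a polynomial ring modulo one relation of degree $r$. For $p<r$, the series $\bar J_p$ is the factor $I_1\cdots I_p$ by which $\Theta$ acts on $H^{2p}(X)$. For $p\ge r$ it is $\bar E_P^{-1}$. By \cite{Po},
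\[
I_p=I_{n+1-p},\qquad I_1\cdots I_n=\bar E_P^{-1},\qquad I_p=1\quad(r<p\le n).
\]
Hence
\begin{align*}
\frac12\sum_{p=2}^{n-1}(p-1)\log(\bar J_p\bar E_P)&=-\frac12\sum_{p=1}^n\binom{p-1}2\log I_p\\
&=-\sum_{p=1}^n\frac{(n+1-2p)^2}{16}\log I_p+\frac{(n-1)(n-3)}{16}\log\bar E_P .
\end{align*}

For $l\ge2$ all $g_i$ vanish. For $l=1$ the only nonzero one belongs to the zero section. It equals $(T-t)/r$, and $\int_{\PP^{r-1}}c_{r-1}(X)=r-r\binom r2$. So (\ref{final}) gives
\[
\sum_{d\ge1}N_{1,d}\,e^{dT}=\frac{r(r-1)-2}{48}(T-t)-\frac{r+l}{48}\log\bar E_P-\sum_{p=l}^r\frac{(r+l-2p)^2}{16}\log I_p .
\]
After pairing $I_p$ with $I_{r+l-p}$, this is \cite[theorem 1.2]{Hu}, for both parities of $r+l$.

\subsection*{A non-isolated singularity}

Let $X=T^*\PP^1\times\C$. The polygon $P$ is a triangle with one side $F$ of length two. The weight of the factor $\C$ is $\ell_F$. Put $\hbar=h-\ell_F$.

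The mirror map is $q=Q/(1+Q)^2$. The only nonzero $g_i$ is $\log(1+Q)$, and its divisor satisfies $\int_XD_i\,c_2(X)=2\hbar/\ell_F$. We have
\[
\bar E_P=\bar E_F=\bar J_2^{-1}=1-4q=\Big(\frac{1-Q}{1+Q}\Big)^2 ,
\]
and all other $\bar E_\Gamma$ equal $1$. The right side of (\ref{mainB}) is
\[
-\frac{\hbar}{12\ell_F}\log(1+Q)-\frac{\hbar}{24\ell_F}\log(1-4q)=-\frac{\hbar}{12\ell_F}\log(1-Q).
\]
So $N_{1,d}=\hbar/(12\,d\,\ell_F)$, in agreement with \cite{Ma}.

\end{document}
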